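\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\Fb}{\bar{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
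\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\hF}{h_{\rm F}}
\newcommand{\hAr}{h_{\rm Ar}}
\newcommand{\hNT}{h_{\rm NT}}

\begin{document}

\title{Small points and the effective Shafarevich conjecture\\ for Galois covers of curves of genus at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Szpiro's small points conjecture and the effective Shafarevich conjecture for all curves over number fields which are geometrically Galois covers of the projective line or of an elliptic curve. Both conjectures were known for cyclic covers of the line of prime degree. The new cases include all superelliptic and all bielliptic curves, and all curves of genus three with a nontrivial automorphism. The proof also applies to a class of covers which are not Galois, and in particular to every non-arithmetic curve commensurable with a hyperelliptic curve. Our bounds are polynomial in the discriminant of the ground field and in the product of the bad primes.

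\vspace{2ex}\noindent
2020 \emph{Mathematics Subject Classification}. Primary 11G30. Secondary: 14G40, 14H30.
\end{abstract}

\section{Introduction}

\subsection{Heights, good reduction, and small points}

Let $K$ be a number field and $Y$ a curve of genus $g\geq 2$ over $K$. Curves over a field of characteristic zero will always be smooth, projective and geometrically connected. We begin by fixing the invariants of $Y$ that we want to bound.

Choose a finite extension $L/K$ over which $Y$ is semistable, and let $\Y$ be the minimal regular model of $Y_L$ over the ring of integers $\oo_L$. The module
\[
   M:=H^0(\Y,\omega_{\Y/\oo_L})
\]
is projective of rank $g$. At each infinite place we give it the hermitian norm $\|\omega\|^2=\frac{i}{2}\int\omega\wedge\bar\omega$. The \emph{stable Faltings height} of $Y$ is
\[
   \hF(Y):=\frac{\widehat{\deg}\det M}{[L:\QQ]}.
\]
Let $\bar\omega_\Y$ be the dualizing sheaf with its Arakelov metric, and let $\delta_v$ be the number of geometric singular points of the fiber of $\Y$ at a finite place $v$. We set
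\[
   e(Y):=\frac{(\bar\omega_\Y,\bar\omega_\Y)}{[L:\QQ]},\qquad
   \Delta(Y):=\frac{\sum_v\delta_v\log {\rm N}v}{[L:\QQ]},\qquad
   \hAr(y):=\frac{(\bar\omega_\Y,y)}{[L:\QQ]}\quad\text{for $y\in Y(L)$.}
\]
None of these numbers depends on $L$. Finally, $\hNT(y)$ denotes the N\'eron--Tate height of the divisor class $(2g-2)y-\Omega_Y$, normalized as in \cite{JvK}.

Let $S$ be a finite set of places of $K$. By Faltings' theorem \cite{Faltings83}, only finitely many curves of genus $g$ over $K$ have good reduction outside $S$. The proof gives no bound for their heights.

\begin{conj}\label{conj:main}
There is an effectively computable constant $c(K,S,g)$ such that the following holds for every curve $Y$ of genus $g$ over $K$ with good reduction outside $S$.
\begin{enumerate}[(i)]
\item (Effective Shafarevich conjecture.) We have $\hF(Y)\leq c(K,S,g)$.
\item (Szpiro's small points conjecture.) There is a point $y\in Y(\Kb)$ with $\hAr(y)\leq c(K,S,g)$.
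\end{enumerate}
\end{conj}

For (i) see \cite{Remond}, and for (ii) see \cite{Szpiro} and \cite[\S 2]{JvK}. Szpiro also proposed a variant of (ii) which asks for two points of bounded N\'eron--Tate height. Each of these statements, if known for all curves, would make the Mordell conjecture effective.

\vspace{2ex}
The known approach goes back to Parshin \cite{Parshin} and Oort \cite{Oort}. They observed that the cross ratios of the branch points of a hyperelliptic curve solve a unit equation. De Jong and R\'emond \cite{dJR} extended this to cyclic covers of $\PP^1$ of prime degree, and proved (i) for these curves. Refinements, and effective bounds for hyperelliptic Weierstrass models, are due to von K\"anel \cite{vK1}, \cite{vK2}. Javanpeykar and von K\"anel \cite{JvK} proved (ii), again for cyclic covers of $\PP^1$ of prime degree. By \cite{Javanpeykar}, both statements also hold for curves whose Belyi degree is effectively bounded in terms of $g$, but such curves are finite in number in each genus. As far as we know, the conjecture has remained open for general cyclic covers of composite degree, for noncyclic Galois covers, and for covers of elliptic curves.

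In this article we prove it for all Galois covers of curves of genus at most one. The argument rests on two facts.
\begin{enumerate}[(a)]
\item
Good reduction of $Y$ keeps the branch points of a tame cover apart, provided that no branch fiber contains an unramified point. A group action is not needed for this.
\item
The Faltings height of a cover of the line can be bounded directly from its branch locus, without an equation for the curve.
\end{enumerate}

\subsection{Completely branched covers}

Let $\phi:Y\to X$ be a finite morphism of curves over $K$, of degree $n$. We write $\gamma$ for the genus of $X$, $B\subset X(\Kb)$ for the branch locus, and $G$ for the geometric monodromy group. For $b\in B$, let $e_b$ be the smallest ramification index of a point above $b$. We put
\[
   \chi(\phi):=2\gamma-2+\sum_{b\in B}\Big(1-\frac{1}{e_b}\Big).
\]

\begin{defn}
The cover $\phi$ is \emph{completely branched} if $e_b\geq 2$ for all $b\in B$. It is \emph{uniform} if, for each $b\in B$, all points above $b$ have the same ramification index.
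\end{defn}

A Galois cover is uniform. A uniform cover is completely branched and satisfies $\chi(\phi)=(2g-2)/n>0$. We will work under the following hypothesis.

\begin{ass}\label{ass:cover}
There is a completely branched cover $\phi:Y\to X$ over $K$ with $\gamma\leq 1$ and $\chi(\phi)>0$.
\end{ass}

Let $d$ be the degree of $K$ and $D_K$ the absolute value of its discriminant. Let $N\geq 1$ be an integer such that $Y$ has good reduction at every finite place not dividing $N$. We set
\begin{equation}\label{eq:parameters}
   \delta:=(3g)^4,\qquad \ell:=d\delta,\qquad Q:=\prod_{p\,\mid\, 2N|G|}p.
\end{equation}
We will see in Lemma \ref{lem:numerical} that $Q\leq 4^{84g}N$.

\begin{thm}\label{thm:main}
There is an effectively computable absolute constant $c$ with the following property. Suppose that $Y$ satisfies Assumption \ref{ass:cover}, and put
\[
   H:=D_K^{\delta}\cdot Q^{\,c\,\ell\log\ell}.
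\]
\begin{enumerate}[(i)]
\item The invariants $\hF(Y)$, $e(Y)$ and $\Delta(Y)$ are at most $H$.
\item There are infinitely many points $y\in Y(\Kb)$ with $\hAr(y)\leq H$ and $\hNT(y)\leq H$.
\end{enumerate}
In particular, Conjecture \ref{conj:main} holds for the curves satisfying Assumption \ref{ass:cover}.
\end{thm}

Assumption \ref{ass:cover} can often be checked over $\CC$. Fix an embedding $\Kb\subset\CC$. Two complex curves are \emph{commensurable} if they have a common finite \'etale cover. A curve is \emph{arithmetic} if its uniformizing Fuchsian group is arithmetic. There are only finitely many arithmetic curves of a given genus \cite{Borel}.

\begin{cor}\label{cor:main}
Assumption \ref{ass:cover}, and hence the conclusion of Theorem \ref{thm:main}, holds in each of the following cases.
\begin{enumerate}[(a)]
\item $Y_{\Kb}$ is a Galois cover of a curve of genus at most one.
\item $Y_{\Kb}$ has at least $g-1$ automorphisms.
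\item $Y_\CC$ is not arithmetic and is commensurable with a curve as in (a), for instance with a hyperelliptic curve.
\end{enumerate}
\end{cor}

\begin{rem}
For cyclic covers of prime degree, the bound for small points in \cite[Theorem 3.1]{JvK} is exponential in a power of $ND_K$. The bound for hyperelliptic curves in \cite[Theorem 3.2]{JvK} is polynomial in $ND_K$, but doubly exponential in $g$. The number $H$ is polynomial in $ND_K$, and $\log H$ is bounded by a polynomial in $g$. Under a weak form of the $abc$ conjecture we obtain a bound which is linear in $\log(ND_K)$, see Corollary \ref{cor:abc}.
\end{rem}

\begin{rem}
The curves satisfying Assumption \ref{ass:cover} form a locus of dimension $2g-1$ in the moduli space. Conjecture \ref{conj:main} remains open for a general curve of genus $g\geq 3$, and we do not claim any new case of the effective Mordell conjecture.
\end{rem}

\subsection{Branch points and differential forms}

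Fact (a) allows us to express the branch locus of a suitable map $Y\to\PP^1$ by solutions of a unit equation. If $\gamma=0$, these solutions are cross ratios, as in the work of Parshin and Oort. If $\gamma=1$, the differences of branch points are integral points on an elliptic curve. We then pass to units by the classical device of dividing these points by two. In both cases the heights of the units are bounded by a theorem of Gy\H{o}ry and Yu \cite{GY}.

To return from the branch locus to the curve, the article \cite{dJR} uses a Kummer equation, which we do not have. General bounds were given by Bilu and Strambi \cite{BS} and by Javanpeykar \cite{Javanpeykar}. The former are exponential in the degree of the cover, and the latter are exponential in the logarithmic height of the branch points. We prove instead a short estimate which is linear in both (Theorem \ref{thm:height}). It is an instance of Bost's slope method \cite{Bost}: we evaluate integral differential forms at $g$ unramified points, and bound the values at every place by the distance to the branch locus.

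\vspace{2ex}
This estimate is the subject of \S \ref{sec:height}. In \S \ref{sec:reduction} we study the reduction of a completely branched cover and derive the unit equations. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in \S \ref{sec:proofs}, and \S \ref{sec:examples} contains some examples.

\section{The Faltings height of a cover of the line}\label{sec:height}

In this section $Y$ is any curve of genus $g\geq 1$ in characteristic zero, and $x:Y\to\PP^1$ is any finite morphism. If $x$ has degree $n$ and geometric monodromy group $G$, we put
\[
   m=m(x):=\gcd\big(|G|,\lcm(1,\ldots,n)\big).
\]
By \cite[Theorem 12]{RS} we have $\log m\leq 1.04\,n$. We write $B_0$ for the set of branch points of $x$ other than $\infty$. This set is not empty, since $g\geq1$.

\subsection{Integral differential forms}\label{subsec:integral}

Let $L$ be a finite extension of $\QQ_p$, with valuation ring $\oo$. Suppose that $Y$ and $x$ are defined over $L$ and that $Y$ has semistable reduction. Let $M\subset H^0(Y,\Omega_Y)$ be the lattice of global sections of the dualizing sheaf of the minimal regular model. We need two properties of $M$.
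\begin{enumerate}[(M1)]
\item
The formation of $M$ commutes with finite extensions of $L$. Indeed, $M$ can also be computed on any semistable model, and such models are preserved by base change.
\item
For every normal model $\Y'$ of $Y$ we have $M\subset H^0(\Y',\omega_{\Y'/\oo})$. See \cite[Corollary 1.2]{KW}.
\end{enumerate}

The next lemma is a version of Lenstra's bound for the different, see \cite[\S 4.1]{Javanpeykar}.

\begin{lem}\label{lem:gauss}
Let $t=(x-a)/\rho$, with $a\in L$ and $\rho\in L^\times$. Let $|\cdot|_w$ be an extension to $L(Y)$ of the Gauss absolute value of $L(t)$. Then for all $\omega\in M$ we have
\[
    |\omega/dt|_w\leq |m|^{-1}.
\]
\end{lem}

\begin{proof}
We may assume that $f:=\omega/dt$ is nonzero. As $w$ varies, the numbers $|f|_w$ are given by the slopes of the Newton polygon of the characteristic polynomial of $f$ over $L(t)$. This finite set of numbers does not change when $L$ is extended. By (M1) we may therefore assume that all $|f|_w$ lie in $|L^\times|$, and that the Galois closure of $L(Y)/L(t)$ has group $G$. Then the local degree $n_w$ of $L(Y)/L(t)$ at $w$ divides $|G|$. As $n_w\leq n$, it divides $m$.

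Let $\Y'$ be the normalization in $L(Y)$ of the projective line over $\oo$ with coordinate $t$. Let $A\subset L(t)$ be the Gauss valuation ring and $A'$ its integral closure in $L(Y)$. The form $dt$ generates the dualizing sheaf of $\PP^1_\oo$ at the generic point of the special fiber. By duality for the finite map $\Y'\to\PP^1_\oo$, the sections of $\omega_{\Y'/\oo}$ above this point are the forms $f'dt$ with $\Tr(f'A')\subset A$. So (M2) gives
\[
   \Tr(fA')\subset A.
\]
After completion, $A'$ becomes the product of the complete valuation rings $\hat\OO_w$. It follows that the local trace $\Tr_w$ maps $f\hat\OO_w$ into $\hat A$.

Choose $z\in L$ with $|z|=|f|_w$. Then $z\in f\hat\OO_w$, and hence $n_wz=\Tr_w(z)\in\hat A$. We conclude that $|f|_w\leq|n_w|^{-1}\leq|m|^{-1}$.
\end{proof}

\subsection{Evaluation at an unramified point}

Let $y$ be a rational point of $Y$ such that $a:=x(y)$ is neither $\infty$ nor a branch point. Then $dx$ generates $\Omega_Y$ at $y$, and we have a linear form
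\[
   \epsilon_y:H^0(Y,\Omega_Y)\to L,\qquad \omega\mapsto (\omega/dx)(y).
\]
Assume that $B_0\subset L$, and let
\[
   R(a):=\min_{b\in B_0}|a-b|.
\]
These definitions make sense both for the $p$-adic field $L$ of \S \ref{subsec:integral} and for $L=\CC$.

\begin{prop}\label{prop:evaluation}
\begin{enumerate}[(i)]
\item
If $L$ is $p$-adic and $\omega\in M$, then $|\epsilon_y(\omega)|\leq |m|^{-1}R(a)^{-1}$.
\item
If $L=\CC$ and $\|\omega\|\leq 1$, then $|\epsilon_y(\omega)|\leq R(a)^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), choose $\rho\in L$ with $|\rho|=R(a)$ and put $t:=(x-a)/\rho$. The polynomial
\[
   q:=\prod_{b\in B_0}\frac{x-b}{a-b}=\prod_{b\in B_0}\Big(1+\frac{\rho}{a-b}\,t\Big)
\]
lies in $\oo[t]$ and has constant term $1$. At a point above $b\in B_0$ with ramification index $e$, the form $dt$ vanishes to order $e-1$ and $q$ vanishes to order $e$. So the function
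\[
   u:=q\cdot\omega/dt
\]
has poles only above $\infty$. Its characteristic polynomial over $L(t)$ is therefore of the form
\[
   T^n+c_1(t)T^{n-1}+\ldots+c_n(t),\qquad c_j\in L[t].
\]
By Lemma \ref{lem:gauss} we have $|u|_w\leq|m|^{-1}$ for all $w$. Hence the Gauss norm of $c_j$ is at most $|m|^{-j}$. In particular, $|c_j(0)|\leq |m|^{-j}$. The number $u(y)=\rho\,\epsilon_y(\omega)$ is a root of $T^n+c_1(0)T^{n-1}+\ldots+c_n(0)$, so its absolute value is at most $|m|^{-1}$. This proves (i).

For (ii), note that the open disk with center $a$ and radius $R(a)$ contains no branch point. It lifts isomorphically to a neighborhood of $y$, on which $\omega=f(x)dx$ with $f$ holomorphic. The mean value inequality gives
\[
   \pi R(a)^2|f(a)|^2\leq\frac{i}{2}\int_{|x-a|<R(a)}\omega\wedge\bar\omega\leq 1,
\]
and (ii) follows.
\end{proof}

\subsection{The height bound}

We write $h$ for the absolute logarithmic Weil height on $\bar\QQ$.

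\begin{thm}\label{thm:height}
Suppose that $x:Y\to\PP^1$ is defined over $\bar\QQ$, and let $s:=|B_0|$. Then
\[
   \hF(Y)\leq g\Big(\sum_{b\in B_0}h(b)+s\log(2s)+\log m\Big).
\]
\end{thm}

\begin{proof}
Choose $s$ integers in the interval $[-s,s]$ which do not belong to $B_0$. There are $sn$ points of $Y$ above them. The Riemann--Hurwitz formula gives
\[
   2g-2\leq -2n+(s+1)(n-1)<sn,
\]
so no nonzero regular differential form vanishes at all of these points. Among them we can therefore find $y_1,\ldots,y_g$ such that $\epsilon_{y_1},\ldots,\epsilon_{y_g}$ are linearly independent. Put $a_i:=x(y_i)$.

Let $L$ be a number field over which $Y$ is defined and semistable, and over which $x$, the $y_i$ and the points of $B_0$ are defined. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value of $\QQ_v$, and put $d_v:=[L_v:\QQ_v]/[L:\QQ]$. Let $\|\cdot\|_v$ denote the operator norm of a linear form. It is taken with respect to the lattice $M$ if $v$ is finite, and with respect to the hermitian norm if $v$ is infinite.

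The element $\epsilon:=\epsilon_{y_1}\wedge\ldots\wedge\epsilon_{y_g}$ is a nonzero rational section of the dual of $\det M$. By the definition of the arithmetic degree and Hadamard's inequality,
\[
   \hF(Y)=\sum_v d_v\log\|\epsilon\|_v\leq\sum_{i=1}^g\sum_v d_v\log\|\epsilon_{y_i}\|_v.
\]
The sum of $d_v\log|m|_v^{-1}$ over the finite places is $\log m$. So Proposition \ref{prop:evaluation} shows that
\[
   \sum_v d_v\log\|\epsilon_{y_i}\|_v
   \leq\log m+\sum_v d_v\log\max_{b\in B_0}|a_i-b|_v^{-1}
   \leq\log m+\sum_{b\in B_0}h(a_i-b).
\]
Since $h(a_i-b)\leq h(b)+\log(2s)$, the theorem follows.
\end{proof}

\section{The branch locus at a place of good reduction}\label{sec:reduction}

We return to the notation of the introduction and fix a cover $\phi:Y\to X$ as in Assumption \ref{ass:cover}. We write $r:=|B|$. Our goal is to construct a map $Y\to\PP^1$ whose branch points are controlled by a unit equation.

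\subsection{Numerical bounds}

\begin{lem}\label{lem:numerical}
We have $2\leq n\leq 84(g-1)$ and $Q\leq 4^{84g}N$. If $\gamma=0$ then $3\leq r\leq 2g+2$. If $\gamma=1$ then $1\leq r\leq 2g-2$.
\end{lem}

\begin{proof}
We have $n\geq2$ because $\gamma<g$. The fiber over $b\in B$ has at most $n/e_b$ points. So the Riemann--Hurwitz formula gives
\[
   2g-2\geq n\chi(\phi)\geq 2\chi(\phi)\geq 4\gamma-4+r.
\]
This proves the upper bounds for $r$. The lower bounds follow from $\chi(\phi)>0$. As in the proof of Hurwitz's bound for automorphism groups, a positive number of the form $2\gamma-2+\sum(1-1/e_b)$ is at least $1/42$. Hence $n\leq84(g-1)$. Finally, every prime divisor of $2|G|$ is at most $n$, and the product of all primes up to $n$ is at most $4^n$.
\end{proof}

\subsection{Admissible reduction}\label{subsec:admissible}

Fix a finite place $v$ of $K$ which does not divide $Q$. Let $F$ be the completion of the maximal unramified extension of $K_v$, and let $k$ be its residue field. We choose a $K$-embedding $\Kb\subset\Fb$. Then $I:=\Gal(\Fb/F)$ acts on $\Kb$ through an inertia group at $v$, and every inertia group at $v$ arises in this way.

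Since $2\gamma-2+r>0$, the pair $(X,B)$ has a stably marked model $\X$ over the valuation ring of a finite Galois extension $F'/F$. By definition, the points of $B$ specialize to distinct smooth points of the special fiber $\X_k$. Let $\Y$ be the normalization of $\X$ in the function field of $Y_{F'}$. The characteristic of $k$ does not divide $|G|$. It is a standard consequence of Abhyankar's lemma that, for all sufficiently large $F'$, the model $\Y$ is semistable and $\Y_k\to\X_k$ is an \emph{admissible cover}. We use the following part of this statement.
\begin{enumerate}[(R1)]
\item
A point of $\Y_k$ is singular if and only if its image in $\X_k$ is singular.
\item
The induced maps between the normalizations of the irreducible components are separable and tame. They are branched only at the marked points and at the points above the nodes.
\item
The ramification indices above the specialization of $b\in B$ are those of $\phi$ above $b$.
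\end{enumerate}
See \cite[Theorem 2.3]{LL} and \cite[Proposition 10.4.30]{Liu} for Galois covers. The general case follows by taking a quotient of the Galois closure; see also \cite[\S 3]{Mochizuki} and \cite{Helminck}.

For Galois covers, the relation between the reduction of $Y$ and the specialization of $B$ is studied in \cite{LL}. The following argument uses only that $\phi$ is completely branched.

\begin{prop}\label{prop:smooth}
The model $\X$ is smooth. The reduction map $\red:X(\Fb)\to\X_k(k)$ is injective on $B$, and
\[
   \red(\sigma P)=\red(P)\qquad\text{for all $P\in X(\Fb)$ and $\sigma\in I$.}
\]
In particular, $I$ fixes every point of $B$.
\end{prop}

\begin{proof}
Suppose that $\X_k$ is singular. Let $Z$ be the normalization of an irreducible component of $\Y_k$, let $C$ be the normalization of its image in $\X_k$, and let $j$ be the degree of $Z\to C$. We write $g_Z,g_C$ for the genera, $\nu_Z,\nu_C$ for the numbers of points lying above nodes, and $r_C$ for the number of marked points on $C$.

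By (R1) and (R2), the points of $Z$ above nodes contribute $j\nu_C-\nu_Z$ to the ramification divisor of $Z\to C$. By (R3), the fiber above a marked point has at most $j/2$ elements, because $\phi$ is completely branched. The Riemann--Hurwitz formula now gives
\begin{equation}\label{eq:component}
    2g_Z-2+\nu_Z\;\geq\; j\Big(2g_C-2+\nu_C+\frac{r_C}{2}\Big).
\end{equation}
Since $\X_k$ is connected and singular, we have $\nu_C\geq1$. So the right hand side of \eqref{eq:component} can only be negative if $g_C=0$, $\nu_C=1$ and $r_C\leq 1$. This is excluded by the stability of the marked curve $\X_k$.

It follows that $\Y_k$ has no smooth rational component which meets the rest of $\Y_k$ in a single point. The stable model of $Y_{F'}$ is therefore obtained from $\Y$ by contracting chains of smooth rational components with $\nu_Z=2$. Each such chain is contracted to a node. As $\Y_k$ is singular by (R1), the special fiber of the stable model is singular as well. But $Y$ has good reduction at $v$, and the stable model is unique. This contradiction shows that $\X$ is smooth. Injectivity of $\red$ on $B$ is part of the definition of $\X$.

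By (R1), $\Y$ is smooth, too. By uniqueness, it is the base change of the smooth model of $Y_F$. The models $\X$ and $\Y$ are canonical, so $\Gal(F'/F)$ acts on both, compatibly with the map $\Y\to\X$. Since $k$ is algebraically closed, the action on $\Y_k$ is trivial. The map $\Y_k\to\X_k$ is surjective, so the action on $\X_k(k)$ is trivial as well. We may take $F'$ so large that $P\in X(F')$, and we obtain $\red(\sigma P)=\red(P)$.

Finally, $I$ permutes $B$ because $\phi$ is defined over $K$. As $\red$ is injective on $B$, this permutation action is trivial.
\end{proof}

\subsection{Unit equations}

\begin{defn}\label{def:U}
Let $\Lambda\subset\Kb$ be the set of all $\lambda$ with the following properties.
\begin{enumerate}[(a)]
\item The extension $K(\lambda)/K$ has degree at most $\delta$ and is unramified at all finite places not dividing $Q$.
\item Both $\lambda$ and $1-\lambda$ are units at all finite places not dividing $Q$.
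\end{enumerate}
We put $U:=\sup\big(\{1\}\cup\{h(\lambda)\mid\lambda\in\Lambda\}\big)$.
\end{defn}

\begin{prop}\label{prop:map}
There is a finite morphism $Y_{\Kb}\to\PP^1$ of degree at most $168g$ which has at most $3g$ branch points other than $\infty$, each of height at most $9U$.
\end{prop}

\begin{proof}
The morphism will be $x\circ\phi$, for a suitable function $x$ on $X_{\Kb}$. To verify the local conditions of Definition \ref{def:U} we use the notation of \S \ref{subsec:admissible}, for an arbitrary place $v\nmid Q$ and an arbitrary embedding $\Kb\subset\Fb$.

Assume first that $\gamma=0$. Choose distinct points $b_1,b_2,b_3\in B$, and let $x:X_{\Kb}\to\PP^1$ be the isomorphism sending them to $0,1,\infty$. Let $b$ be any other point of $B$. Then $\lambda:=x(b)$ lies in the field $K(b_1,b_2,b_3,b)$, which has degree at most $r^4\leq\delta$ over $K$. By Proposition \ref{prop:smooth}, this field is fixed by $I$. Since $b_1,b_2,b_3$ have distinct reductions, $x$ extends to an isomorphism from $\X$ to the projective line. The reduction of $b$ differs from those of the $b_i$, so $\lambda$ and $1-\lambda$ are units. We have shown that $\lambda\in\Lambda$. Hence $x\circ\phi$ has the required properties, by Lemma \ref{lem:numerical}.

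Now assume that $\gamma=1$. Choose a point $O\in B$ and consider the elliptic curve $E:=(X_{\Kb},O)$. Let $T_1,T_2,T_3$ be its points of order two. Let $x:E\to E/\{\pm1\}\cong\PP^1$ be the quotient map, normalized by
\[
   x(O)=\infty,\qquad x(T_1)=0,\qquad x(T_2)=1.
\]
We put $\lambda:=x(T_3)$. For $P\in B\setminus\{O\}$ we choose a point $P'$ with $2P'=P$, and put $\mu:=x(P')$. We claim that $\lambda,\mu\in\Lambda$.

The function $x$ and the number $\lambda$ are defined over $K(O,E[2])$, a field of degree at most $6r$ over $K$. The number $\mu$ lies in $K(O,E[2],P,P')$, which has degree at most $24r^2\leq\delta$. By Proposition \ref{prop:smooth}, $\X$ is an elliptic scheme with origin $O$. The residue characteristic is odd, so $\red$ is injective on $E[2]$. The group $I$ fixes $O$ and $P$. It therefore acts on $E(\Kb)$ by group automorphisms, and it permutes $E[2]$. Since $\red$ is invariant under $I$, this permutation action is trivial. For $\sigma\in I$, the point $\sigma P'-P'$ lies in $E[2]$ and reduces to zero. So $\sigma P'=P'$. This proves Condition (a) for $\lambda$ and $\mu$.

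The points $O,T_1,T_2$ have distinct images in $\X_k/\{\pm 1\}$. Hence $x$ identifies $\X/\{\pm1\}$ with the projective line, and the only points of $\X_k$ above $\infty,0,1$ are the reductions of $O,T_1,T_2$. The reduction of $T_3$ is not one of these. Neither is the reduction of $P'$, because $2\red(P')=\red(P)\neq\red(O)$. This proves Condition (b), and the claim.

The curve $E$ has the equation $y^2=x(x-1)(x-\lambda)$ over $\Kb$, and the duplication formula reads
\[
   x(P)=\frac{(\mu^2-\lambda)^2}{4\mu(\mu-1)(\mu-\lambda)}.
\]
Numerator and denominator have degree at most $4$ in $\mu$ and at most $2$ in $\lambda$. In each of them, the absolute values of the coefficients add up to at most $16$. It follows that
\[
   h(x(P))\leq 4h(\mu)+2h(\lambda)+\log 16\leq 9U.
\]
The map $x\circ\phi$ has degree $2n\leq168g$. Its finite branch points are $0,1,\lambda$ and the numbers $x(P)$ with $P\in B\setminus\{O\}$. There are at most $r+2\leq 3g$ of them.
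\end{proof}

\section{Bounding the Arakelov invariants}\label{sec:proofs}

We can now combine the two previous sections. We first bound all invariants of $Y$ by a multiple of $U$, and then estimate $U$. The last subsection deduces Corollary \ref{cor:main}.

\subsection{From the Faltings height to small points}

We need the following results from Arakelov theory. They hold for every curve of genus $g\geq2$ over a number field.
\begin{enumerate}[({A}1)]
\item
We have $e(Y)\geq0$, and the Noether formula
\[
    12\hF(Y)=e(Y)+\Delta(Y)+\delta_{\rm F}(Y)-4g\log(2\pi)
\]
holds (\cite{Faltings84}, \cite{MB}). Here $\delta_{\rm F}(Y)$ is the average of Faltings' delta invariant over the complex embeddings of the ground field.
\item
We have $\delta_{\rm F}(Y)>-2g\log(2\pi^4)$ (Wilms, \cite{Wilms}).
\item
There are infinitely many $y\in Y(\Kb)$ with $(2g-2)\hAr(y)\leq e(Y)+1$. This follows from \cite[Theorem 6.3]{Zhang}, see \cite[Lemma 4.3]{JvK}.
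\item
For all $y\in Y(\Kb)$ we have $\hNT(y)\leq 2g(g-1)\hAr(y)$ (\cite[Lemma 4.4]{JvK}).
\end{enumerate}

\begin{prop}\label{prop:invariants}
Under Assumption \ref{ass:cover}, Statements (i) and (ii) of Theorem \ref{thm:main} hold with $1400\,g^4U$ in place of $H$.
\end{prop}

\begin{proof}
We apply Theorem \ref{thm:height} to the map from Proposition \ref{prop:map}. For this map we have $s\leq 3g$ and $\log m\leq 175g$. Hence
\[
   \hF(Y)\leq g\big(27gU+3g\log(6g)+175g\big)\leq 110\,g^3U.
\]
By (A1) and (A2), the nonnegative numbers $e(Y)$ and $\Delta(Y)$ satisfy
\[
   e(Y)+\Delta(Y)\leq 12\hF(Y)+18g\leq 1330\,g^3U.
\]
By (A3) and (A4), there are infinitely many points $y$ for which both $\hAr(y)$ and $\hNT(y)$ are at most $g(e(Y)+1)\leq1400\,g^4U$.
\end{proof}

\subsection{Heights of units}

Let $L$ be a number field of degree $j$. Let $T$ be a finite set of places of $L$ which contains all infinite places and at least one finite place. We write $P_T$ for the largest norm of a prime in $T$, $R_T$ for the $T$-regulator, and $\log^*z:=\max(1,\log z)$. We use \cite[Theorem 1]{GY} in the following weakened form. There is an effective absolute constant $c_0$ such that
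\begin{equation}\label{eq:GY}
   h(\lambda)\leq (2j|T|)^{c_0|T|}\,P_T\,R_T\log^*R_T
\end{equation}
whenever $\lambda$ and $1-\lambda$ are $T$-units of $L$. The $T$-regulator is at most the product of the class number, the regulator, and the numbers $\log {\rm N}\mathfrak{p}$ for the primes $\mathfrak{p}\in T$. So \cite[Theorem 6.5]{Lenstra} gives
\begin{equation}\label{eq:regulator}
   R_T\leq (2j)^j\,D_L^{1/2}(\log^*D_L)^{j-1}\prod_{\mathfrak{p}\in T}\log {\rm N}\mathfrak{p}.
\end{equation}

\begin{lem}\label{lem:units}
There is an effective absolute constant $c_1$ such that $U\leq D_K^\delta\, Q^{\,c_1\ell\log\ell}$.
\end{lem}

\begin{proof}
We write $\alpha\preceq\beta$ if $\alpha\leq\beta\, Q^{\,c'\ell\log\ell}$ for some effective absolute constant $c'$. Let $t\geq1$ be the number of prime divisors of $Q$. Then $2^t\leq Q$ and $t^t\leq(t!)^2\leq Q^2$. It follows that
\begin{equation}\label{eq:absorb}
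    (\ell t)^{\ell t}\preceq 1.
\end{equation}

Let $\lambda\in\Lambda$ and $L:=K(\lambda)$, a field of degree $j\leq\ell$. At a prime $\mathfrak{p}$ of $L$ with ramification index $e$ over $K$, the different of $L/K$ has exponent at most $e-1+\operatorname{ord}_{\mathfrak{p}}(e)$ (\cite[III, \S 6]{Serre}). So each prime $p\mid Q$ contributes a factor of at most $(p\delta)^j$ to the norm of the different, and the other primes contribute nothing. Hence
\begin{equation}\label{eq:disc}
   D_L\leq D_K^\delta\,Q^\ell\,\ell^{\,\ell t}\preceq D_K^\delta.
\end{equation}

Let $T$ consist of the infinite places of $L$ and the places dividing $Q$. Then $|T|\leq 2\ell t$, and the product of the norms of the primes in $T$ is at most $Q^\ell$. By \eqref{eq:absorb}, the first two factors on the right hand side of \eqref{eq:GY} are $\preceq1$. Since $\log^*D_L\leq 4jD_L^{1/(4j)}$, the inequality \eqref{eq:regulator} gives $R_T\preceq D_L^{3/4}$. The function $z\log^*z$ is increasing, and it is at most $2z^{4/3}$ for $z\geq1$. So $R_T\log^*R_T\preceq D_L$. We conclude from \eqref{eq:GY} and \eqref{eq:disc} that $h(\lambda)\preceq D_K^\delta$.
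\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $1400\,g^4\leq 2^\delta\leq Q^{\ell}$. So Proposition \ref{prop:invariants} and Lemma \ref{lem:units} prove (i) and (ii), with $c:=c_1+1$. If $Y$ has good reduction outside $S$, we take for $N$ the product of the residue characteristics of the finite places in $S$. Since $Q\leq4^{84g}N$, the number $H$ is then effectively bounded in terms of $K$, $S$ and $g$.
\end{proof}

The $abc$ conjecture for number fields of bounded degree, as stated in \cite[\S 3]{JvK}, implies the hypothesis of the next statement. It is enough to know that conjecture with some fixed exponents.

\begin{cor}\label{cor:abc}
Suppose that there is a constant $C$ with the following property. If $L$ is a number field of degree at most $\ell$, $q\geq2$ is an integer, and $\lambda,1-\lambda\in L$ are units at all finite places not dividing $q$, then $h(\lambda)\leq C\log(qD_L)$. Then Theorem \ref{thm:main} holds with
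\[
    H=C'\log(2ND_K),
\]
where $C'$ is effectively computable from $C$, $d$ and $g$.
\end{cor}

\begin{proof}
By \eqref{eq:disc} and the inequalities $2^t\leq Q\leq 4^{84g}N$, the hypothesis bounds $U$ by such a multiple of $\log(2ND_K)$. Now apply Proposition \ref{prop:invariants}.
\end{proof}

\subsection{Galois covers and commensurable curves}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In each case it suffices to find a uniform cover $Y\to X$ over $K$ such that $X$ has genus at most one.

Let $A:=\Aut(Y_{\Kb})$. The fixed field of $A$ in $\Kb(Y)$ is stable under $\Gal(\Kb/K)$. So the quotient map by $A$ descends to a uniform cover $Y\to X_1$ over $K$. In Case (a), the curve $(X_1)_{\Kb}$ is dominated by a curve of genus at most one, and we take $X:=X_1$.

In Case (b) we are done unless $X_1$ has genus $\gamma_1\geq2$. If it does, then
\[
   2g-2\geq|A|(2\gamma_1-2)\geq(g-1)(2\gamma_1-2).
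\]
This forces $\gamma_1=2$, and it forces $Y\to X_1$ to be \'etale. The composition of $Y\to X_1$ with the canonical double cover $X_1\to\PP^1_K$ is then uniform.

In Case (c), write $Y(\CC)=\Gamma\backslash\HH$, where $\HH$ is the upper half plane and $\Gamma\subset{\rm PSL}_2(\RR)$ is a torsion free cocompact lattice. By hypothesis, there is a lattice $\Gamma_1$ commensurable with $\Gamma$ such that $\Gamma_1\backslash\HH$ has genus at most one. Let $\Gamma^*$ be the commensurator of $\Gamma$ in ${\rm PSL}_2(\RR)$. Since $\Gamma$ is not arithmetic, a theorem of Margulis \cite[Chapter IX]{Margulis} says that $\Gamma$ has finite index $n$ in $\Gamma^*$. We obtain a uniform cover
\[
   \phi:Y_\CC\to X^*:=\Gamma^*\backslash\HH.
\]
As $\Gamma_1\subset\Gamma^*$, the curve $X^*$ has genus at most one.

It remains to descend $\phi$ to $K$. Any uniform cover $Y_\CC\to X'$ is a covering of orbifolds, if we give each branch point $b$ the order $e_b$. It is therefore of the form $\Gamma\backslash\HH\to\Gamma'\backslash\HH$, for a Fuchsian group $\Gamma'$ containing $\Gamma$ with finite index. Such a group lies in $\Gamma^*$. So $\phi$ factors through every uniform cover with source $Y_\CC$, and this property determines $\phi$ up to an isomorphism of its target. The property is preserved under conjugation by $\Aut(\CC/K)$. It follows that the morphism
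\[
    Y_\CC\to\operatorname{Sym}^nY_\CC,\qquad y\mapsto\phi^*(\phi(y)),
\]
is invariant under $\Aut(\CC/K)$, and hence defined over $K$. Let $X$ be the normalization of its image over $K$. Then $Y\to X$ is a $K$-model of $\phi$.
\end{proof}

\section{Examples}\label{sec:examples}

We describe some families to which Theorem \ref{thm:main} applies. The last example shows why we need the cover to be completely branched.

\begin{exa}
Let $Y$ be a curve of genus at least two with an affine equation
\[
   y^n=f(x),\qquad f\in K[x].
\]
Corollary \ref{cor:main} (a) applies for every $n$, whatever the multiplicities of the roots of $f$ are. The field $K$ need not contain the $n$th roots of unity. For the cover given by $x$ we have $Q\leq 2nN$.
\end{exa}

\begin{exa}
The bielliptic curves of genus $g$ form a family of dimension $2g-2$. For $g=3$, the nonhyperelliptic ones are geometrically the smooth plane quartics
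\[
   y^4+q_2(x,z)\,y^2+q_4(x,z)=0,
\]
where $q_i$ is a binary form of degree $i$. The only nontrivial automorphism of a general such quartic is $y\mapsto-y$, so it is not a Galois cover of the line. Here the proof goes through the case $\gamma=1$ of Proposition \ref{prop:map}.

More generally, Corollary \ref{cor:main} (b) covers every curve of genus three with a nontrivial geometric automorphism. Over $\QQ$, all these curves satisfy
\[
   \hF(Y)\leq(2N)^{c_2},
\]
with an effective absolute constant $c_2$.
\end{exa}

\begin{exa}
Let $r\geq6$ be even, and consider covers $\phi:Y\to\PP^1$ of degree five with $r$ branch points, each of cycle type $(2,3)$. Over $\bar\QQ$, such covers exist for every choice of the branch points. For instance, take the local monodromy
\[
   \sigma,\sigma^{-1},\tau,\tau^{-1},\ldots,\tau,\tau^{-1},\qquad \sigma=(1\,2)(3\,4\,5),\quad\tau=(1\,3)(2\,4\,5).
\]
The curve $Y$ has genus $3r/2-4$, and the monodromy group is $S_5$. The cover is not uniform. It is completely branched, with $\chi(\phi)=r/2-2>0$. So Theorem \ref{thm:main} applies over any field of definition of $\phi$, with $Q\leq30N$.
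\end{exa}

\begin{exa}
Fix a smooth plane quartic $Y$ over $K$, and let $\phi:Y\to\PP^1$ be the projection from a general point $P\in\PP^2(K)$. This cover has twelve simple branch points, and every branch fiber contains two unramified points. Let $v$ be a place of large residue characteristic. We can choose $P$ so that its reduction lies on a bitangent of the reduction of $Y$, but not on the curve. Then two branch points have the same reduction, although $Y$ has good reduction at $v$. So Proposition \ref{prop:smooth} fails for covers which are not completely branched.
\end{exa}

\end{document}
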